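# Alternating parity word automata have polynomial weak equivalents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every alternating parity automaton on infinite words with $n$ states and $d$ priorities has an equivalent alternating weak automaton with $O(n^3d\log^2 n)$ states. The best previous bound was quasi-polynomial. Using the recent polynomial-time algorithm for $\ell_\infty$-contractions, we also obtain a translation that runs in polynomial time. Finally, we improve the lower bound from $\Omega(n\log n)$ to $\Omega(n^2)$. This bound already holds for Büchi automata over three letters, so the quadratic translation of Kupferman and Vardi is optimal.

## 1. Introduction

Alternating weak automata recognise all $\omega$-regular languages. How much larger must they be than alternating Büchi or parity automata? For $n$ states and $d$ priorities, the following bounds on the number of states were known.

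| Source automaton | Bound | Reference |
|---|---|---|
| Büchi, co-Büchi | $O(n^2)$ | Kupferman–Vardi [2] |
| parity | $n^{d+O(1)}$ | Kupferman–Vardi [3] |
| parity | $n^{O(\log n\cdot\log(d/\log n))}$ | Boker–Lehtinen [4] |
| parity | $n^{O(\log(d/\log n))}$, polynomial if $d=O(\log n)$ | Daviaud–Jurdziński–Lehtinen [5] |
| all of these | $\Omega(n\log n)$ | Kupferman–Vardi [2] |

The parity question is described as wide open in [5], and both gaps are recorded in [6]. To my knowledge, neither has been narrowed since. Parity games have recently been shown to be solvable in polynomial time (see [9, 11]). This does not itself give a translation, because an automaton must determine the winner of an infinite game that need not be periodic.

We prove three results.

**Theorem 1.** Every alternating parity automaton with $n$ states and priorities in $\{1,\dots,d\}$ has an equivalent alternating weak automaton with at most $2(\rho+1)\,n\,(d\ell+2)$ states, where
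$$\ell=\lceil\log_2(n+1)\rceil,\qquad \rho=n+\lceil n^2\ln((n+1)(d+1))\rceil .$$
One may assume $d\le n+1$, so this is $O(n^3d\log^2n)$.

**Theorem 2.** An equivalent alternating weak automaton can be computed in deterministic polynomial time. In particular, its transition formulas have polynomial length.

**Theorem 3.** For every $t\ge1$ there is an alternating Büchi automaton with $3t+1$ states and three letters such that every equivalent alternating weak automaton has at least $t(t+1)/2$ states.

Thus the blow-up from parity to weak is polynomial, and hence so is the blow-up from parity to Büchi. The blow-up from Büchi to weak, and by duality from co-Büchi to weak, is $\Theta(n^2)$.

Theorems 1 and 3 use only classical facts. Theorem 2 also uses one recent result, stated as Fact 10. Some such ingredient is unavoidable, since Theorem 2 over a one-letter alphabet solves parity games in polynomial time [5].

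**Method and credit.** Our notation follows Janssen's treatment of alternating interface automata [1]. There, specifications are elements of a free distributive lattice, and letters act on them by substitution, as in [7]. Partial specifications are combined by lattice operations, and the combination is tested against a black box.

Our procedure resembles this, with the tail of the input word as the black box and the possible certificates of acceptance as the partial specifications. We combine all surviving certificates by a threshold operation and test the result with a weak automaton. A passed test identifies new winning states. A failed test permanently refutes a $1/n$ fraction of the certificates.

Elimination by a central query is inspired by the query algorithm of Chen, Li and Yannakakis [8]. The use of Ramsey's theorem goes back to Büchi. Our ranked certificates are a form of the usual progress measures [12].

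## 2. Preliminaries

### 2.1 Automata

Let $\mathcal D(Q)$ be the free distributive lattice on a finite set $Q$. Its elements are the positive Boolean formulas over $Q$, including $\top$ and $\bot$, up to equivalence and ordered by implication. Write $S\models\varphi$ if setting exactly the elements of $S$ to true satisfies $\varphi$. Write $\varphi[r\mapsto\psi_r]$ for substitution, and $[d]=\{1,\dots,d\}$.

An *alternating parity automaton* $\mathcal A$ has states $Q$, an initial state $q_0$, transitions $\delta:Q\times\Sigma\to\mathcal D(Q)$ and priorities $\Omega:Q\to[d]$. Put $n=|Q|$.

The acceptance game on $w=w_0w_1\cdots$ is played as follows. At $(i,q)$, Eve chooses $S\models\delta(q,w_i)$, Adam chooses $p\in S$, and play continues at $(i+1,p)$. A player who is stuck loses. Eve wins an infinite play if the largest priority seen infinitely often is even. Let $W_i$ be the set of states $q$ such that Eve wins from $(i,q)$. The word is accepted if $q_0\in W_0$.

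A *Büchi* automaton has priorities in $\{1,2\}$. An automaton is *weak* if the priority is constant on each strongly connected component of its transition graph.

We use two standard facts. Parity games are positionally determined [13]. Dualising all formulas and adding one to all priorities complements the language of every state.

### 2.2 Summaries

The *outcome* of a finite part of a play is the pair $(c,p)$, where $c$ is the largest priority of a state entered and $p$ is the last state. Let $O=[d]\times Q$, and abbreviate $c_r=\max(c,\Omega(r))$. Define $e_u(q)\in\mathcal D(O)$ by
$$e_\varepsilon(q)=(1,q),\qquad e_{ua}(q)=e_u(q)\big[(c,p)\mapsto\delta(p,a)[r\mapsto(c_r,r)]\big].$$
This is the "after" operation of [1], with priorities recorded. By induction on $u$, we have $S\models e_u(q)$ exactly when Eve can *force $S$ from $q$ across $u$*. This means she can ensure that, while $u$ is read, either Adam gets stuck or the outcome lies in $S$.

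A *summary* is any map $e:Q\to\mathcal D(O)$. There are finitely many summaries, and we order them pointwise.

Each summary defines a finite parity game $\Gamma(e)$. At $q$, Eve chooses $S\models e(q)$ and Adam chooses $(c,p)\in S$. Priority $c$ is emitted and play continues at $p$. Let $\operatorname{Win}(e)\subseteq Q$ be Eve's winning region.

**Lemma 4.** Let $i_0<i_1<\cdots$ be positions, and let $u_k=w[i_k,i_{k+1})$.

1. If $e\le e_{u_k}$ for all $k$, then $\operatorname{Win}(e)\subseteq W_{i_k}$ for all $k$.
2. If $e\ge e_{u_k}$ for all $k$, then $W_{i_k}\subseteq\operatorname{Win}(e)$ for all $k$.

*Proof.* (1) Whenever her winning strategy in $\Gamma(e)$ chooses $S$, Eve forces $S$ across the next factor. She treats the outcome as Adam's reply in $\Gamma(e)$.

(2) Let $\sigma$ be a winning strategy in the acceptance game. While playing $\Gamma(e)$, Eve maintains a $\sigma$-play that ends at a factor boundary. She offers the set of outcomes of all its $\sigma$-continuations across the next factor. This is a legal move by the hypothesis. She then extends the play by a continuation that has the outcome Adam chose.

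In both cases, Eve is never stuck, and corresponding infinite plays have the same largest recurring priority. ∎

### 2.3 Equation systems

A *system* is a finite set of variables, partitioned into an ordered list of *blocks*. Each variable $x$ has an equation
$$x(i)=\varphi_{x,w_i}(i+1)\qquad(i\in\mathbb N).$$
Here $\varphi_{x,a}$ is a Boolean formula, evaluated at position $i+1$. It may use variables of earlier blocks arbitrarily, and variables of the block of $x$ positively. On a word $w$, we take the least solution, block by block.

**Lemma 5.** If $x$ is a variable of a system with $m$ variables, then $\{w:x(0)\text{ holds}\}$ is recognised by a weak automaton with $2m$ states. The automaton is computable from the system in polynomial time.

*Proof.* For each variable $y$, take a state $y$ of priority 1 and a state $\bar y$ of priority 2. Their transitions on $a$ are the negation normal forms of $\varphi_{y,a}$ and $\neg\varphi_{y,a}$, with each $\neg z$ replaced by $\bar z$. Every cycle stays within one block and one polarity, so the automaton is weak.

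We show by induction on blocks that Eve wins from $(i,y)$ exactly when $y(i)$ holds, and from $(i,\bar y)$ exactly when it fails. From $(i,y)$, she wins if and only if she can force, in finitely many steps, that Adam gets stuck or that play enters an earlier block at a position winning for her. The winning region of this reachability game is the least solution of the block's equations. The claim for $\bar y$ follows by duality. ∎

A *predicate* is a Boolean formula over variables already introduced. We identify it with the set of positions where it holds. A *constant* is a predicate whose value may depend on the word but not on the position. We use two basic constructions.

**Finiteness.** For a predicate $\pi$, the equation
$$\mathrm{Later}_\pi(i)=\pi(i+1)\vee\mathrm{Later}_\pi(i+1)$$
says that $\pi$ holds somewhere after $i$. Hence $\mathrm{Fin}_\pi=\mathrm{Later}_{\neg\mathrm{Later}_\pi}$ is a constant saying that $\pi$ is finite. This costs two variables.

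**Reachability.** Let $P\subseteq\mathbb N$ and $T\subseteq O$. Write $\operatorname{Reach}(i,q,T,P)$ if, from $(i,q)$, Eve can ensure that either Adam gets stuck or, at some $j\in P$ with $j>i$, the outcome of the play from $i$ to $j$ lies in $T$. The position $j$ may depend on the play.

Suppose $P$ is a predicate and membership in $T$ is given by constants. Introduce one block for each $c=d,\dots,1$, with equations
$$R^T_{c,p}(i)=\delta(p,w_i)\Big[r\mapsto\big(P(i+1)\wedge(c_r,r)\in T\big)\vee R^T_{c_r,r}(i+1)\Big].\tag{1}$$
These are the attractor equations for the acceptance game extended with the largest priority seen so far. So $R^T_{1,q}(i)$ is equivalent to $\operatorname{Reach}(i,q,T,P)$. This costs $nd$ variables.

**Lemma 6.** Suppose $Y\subseteq W_i$ for all $i\in P$, and $Y=W_j$ for some positive $j\in P$. Then $w$ is accepted if and only if $\operatorname{Reach}(0,q_0,[d]\times Y,P)$.

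*Proof.* If Eve reaches $Y$ at a position in $P$, she can win from there. Conversely, a winning strategy stays in the winning region. So it is in $Y$ at position $j$, unless Adam is already stuck. ∎

## 3. Combining certificates

A *certificate* is a pair $(Z,G)$, with $Z\subseteq Q$ and $G\subseteq Z\times[d]\times Z$, such that the largest label on every closed walk of $G$ is even. Write $G(q)=\{(c,p):(q,c,p)\in G\}$. A positional winning strategy for Eve in $\Gamma(e)$ gives a certificate with $Z=\operatorname{Win}(e)$ and $G(q)\models e(q)$ for all $q\in Z$.

Take a linear order on a set $Z\subseteq Q$. For each $c\in[d]$, take a partition of $Z$ into intervals, called *$c$-classes*, such that the partitions get coarser as $c$ increases. Put $(q,c,p)$ in $G$ if either

- the $c$-class of $p$ precedes that of $q$, or
- the two classes are equal and $c$ is even.

Call a pair $(Z,G)$ obtained in this way *ranked*.

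**Lemma 7.**

1. Every ranked pair is a certificate, and its sets $G(q)$, for $q\in Z$, form a chain under inclusion.
2. For every certificate $(Z,G)$ there is a ranked certificate $(Z,G')$ with $G\subseteq G'$.
3. There are at most $N=((n+1)(d+1))^n$ ranked certificates.

*Proof.* (1) An edge with label at most $c$ never leads to a later $c$-class. An edge with odd label $c$ leads to a strictly earlier one. So no closed walk has an odd largest label. If $q$ precedes $q'$, then $G(q)\subseteq G(q')$ by definition.

(2) Let the $c$-classes be the strongly connected components of the subgraph with labels at most $c$. Order the $d$-classes so that no edge leads forward. Then, for $c=d-1,\dots,1$, order the $c$-classes inside each $(c+1)$-class so that no edge with label at most $c$ leads forward. Order each 1-class arbitrarily. An edge with odd label $c$ cannot stay inside a $c$-class, since it would then lie on a closed walk with largest label $c$.

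(3) List $Z$ in order. With each element, record the number of partitions that separate it from the next element. Pad the list to length $n$ with blanks. This list determines the certificate. ∎

The next lemma combines any family of certificates into a single one that, at each of its states, covers a $1/n$ fraction of the family.

**Lemma 8.** Let $Y\subseteq Q$. Let $\mathcal C$ be a nonempty family of certificates $(Z,G)$, each with $Z\not\subseteq Y$. Then there is a ranked certificate $(X,H)$, with $\emptyset\ne X\subseteq Q\setminus Y$, such that for every $q\in X$ at least $|\mathcal C|/n$ members of $\mathcal C$ satisfy
$$q\in Z\quad\text{and}\quad G(q)\subseteq H(q)\cup([d]\times Y).$$

*Proof.* Regard $C=(Z,G)\in\mathcal C$ as the partial specification
$$g_C(q)=\begin{cases}\bigwedge\big(G(q)\setminus([d]\times Y)\big)&\text{if }q\in Z\setminus Y,\\ \bot&\text{otherwise.}\end{cases}$$
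Combine these specifications into the summary
$$g(q)=\bigvee_{\substack{\mathcal C'\subseteq\mathcal C\\|\mathcal C'|\ge|\mathcal C|/n}}\ \bigwedge_{C\in\mathcal C'}g_C(q).$$
Thus $S\models g(q)$ exactly when $S\models g_C(q)$ for at least $|\mathcal C|/n$ members $C$.

We claim that $\operatorname{Win}(g)\neq\emptyset$. Otherwise, Adam has a positional strategy that wins $\Gamma(g)$ from every state. Let $A(q)\subseteq O$ be the set of all his replies to moves of Eve at $q$. Every closed walk along such replies has an odd largest label.

We have $O\setminus A(q)\not\models g(q)$, because his reply to this move would lie both inside and outside $A(q)$. So for each $q$, fewer than $|\mathcal C|/n$ members $C$ satisfy $O\setminus A(q)\models g_C(q)$. There are only $n$ states, so some $C=(Z,G)$ satisfies this for no $q$.

For every $q\in Z\setminus Y$, the set $G(q)\cap A(q)$ therefore contains an outcome whose state lies in $Z\setminus Y$. Since $Z\setminus Y$ is nonempty, these edges contain a cycle. Its largest label is even because it lies in $G$, and odd because it follows Adam's replies. This contradiction proves the claim.

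Put $X=\operatorname{Win}(g)$. This set avoids $Y$, because $g(q)=\bot$ for $q\in Y$. Extend Eve's positional winning strategy to a ranked certificate $(X,H)$ by Lemma 7. Then $H(q)\models g(q)$ for all $q\in X$, which is the required property. ∎

## 4. Proof of Theorem 1

### 4.1 A procedure on infinite words

Fix $w$. The procedure maintains

- an infinite set $P$ of positions, initially $\mathbb N$;
- a set $Y\subseteq Q$, initially empty;
- a list $\Lambda$ of pairs $(q,T)$ with $T\subseteq O$, initially empty.

A pair $(q,T)$ *refutes* $(Z,G)$ if $q\in Z$ and $G(q)\subseteq T$. Let $\mathcal C(Y,\Lambda)$ consist of the ranked certificates that have $Z\not\subseteq Y$ and are refuted by no pair in $\Lambda$.

The procedure runs for $\rho$ rounds. If $\mathcal C(Y,\Lambda)$ is empty, the round does nothing. Otherwise, let $(X,H)$ be the lexicographically first ranked certificate that satisfies Lemma 8 for this family. For $q\in X$, put
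$$T_q=H(q)\cup([d]\times Y),\qquad F_q=\{i\in P:\neg\operatorname{Reach}(i,q,T_q,P)\}.$$
There are two cases.

- **Failure.** Some $F_q$ is infinite. Take the first such $q$, append $(q,T_q)$ to $\Lambda$, and replace $P$ by $F_q$.
- **Success.** All $F_q$ are finite. Replace $Y$ by $Y\cup X$. Keep in $P$ only the positions larger than every element of $\bigcup_qF_q$.

**Invariants.** The following hold throughout.

- (I1) $Y\subseteq W_i$ for all $i\in P$.
- (I2) If $(q,T)\in\Lambda$ and $i<j$ are in $P$, then $T\not\models e_{w[i,j)}(q)$.

Both are preserved when $P$ shrinks. After a failure, (I2) holds for the new pair, because forcing $T_q$ at the particular position $j$ would witness $\operatorname{Reach}(i,q,T_q,P)$.

After a success, let $q\in X$ and let $i$ belong to the new $P$. Since $i\notin F_q$, Eve can force an outcome $(c,p)\in T_q$ at a later position of the old $P$. That position also belongs to the new $P$. If $p$ is in the old $Y$, she wins from there by (I1). Otherwise $(q,c,p)\in H$, and she repeats the argument from $p$.

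If she repeats forever, the largest priorities of the successive segments label an infinite walk in $H$. Its largest recurring label is even, so she wins. This proves (I1).

**Progress.** The family $\mathcal C(Y,\Lambda)$ never grows. Each success enlarges $Y$, so there are at most $n$ successes. By Lemma 8, each failure removes at least a $1/n$ fraction of the family. After $\lceil n\ln N\rceil$ failures, its size is less than one. So the family is empty after $\rho$ rounds.

**The result.** Consider the final $P,Y,\Lambda$. By Ramsey's theorem, there are an infinite $P'\subseteq P$ and a summary $e$ with $e_{w[i,j)}=e$ for all $i<j$ in $P'$.

By positional determinacy and Lemma 7, there is a ranked certificate $(Z,G)$ with $Z=\operatorname{Win}(e)$ and $G(q)\models e(q)$ for all $q\in Z$. By (I2), no pair in $\Lambda$ refutes it. Since $\mathcal C(Y,\Lambda)$ is empty, $Z\subseteq Y$. Lemma 4 and (I1) now give
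$$W_i\subseteq Z\subseteq Y\subseteq W_i\qquad(i\in P').$$
By Lemma 6,
$$w\text{ is accepted}\iff\operatorname{Reach}(0,q_0,[d]\times Y,P).\tag{2}$$
The set $P'$ is used only in this proof. The procedure never has to find it.

### 4.2 Implementing the procedure

For each round, introduce variables that evaluate $\operatorname{Reach}(i,q,T_q,P)$, followed by the constants $\mathrm{Fin}_{F_q}$ for all $q\in Q$. For $q\notin X$, and in idle rounds, take $T_q=F_q=\emptyset$.

The finiteness constants of the earlier rounds determine $Y$ and $\Lambda$, and hence $X$, $H$ and every $T_q$. These objects are therefore given by Boolean functions of earlier variables, and they need no variables of their own. On valuations that cannot occur, we define these functions arbitrarily.

The new $P$ is again a predicate. It is the old $P$ conjoined with a case distinction on constants:

- after a failure at $q$, the condition is $\neg\operatorname{Reach}(i,q,T_q,P)$;
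- after a success, it is $\bigwedge_{q\in X}\big(\operatorname{Reach}(i,q,T_q,P)\wedge\neg\mathrm{Later}_{F_q}(i)\big)$.

Using (1) separately for each $q$ costs $n^2d+2n$ variables per round. With (2) and Lemma 5, this already gives a polynomial bound. The sharper bound comes from the fact that the sets $T_q$ form a chain, by Lemma 7(1).

**Lemma 9.** Let $K=2^\ell-1$. Suppose $T^1\supseteq\dots\supseteq T^K$ are given by constants and $P$ is a predicate. Then $nd\ell$ new variables suffice to express all $R^{T^k}_{c,p}$ as predicates.

*Proof.* An equation may use earlier variables at position $i$ as well as at $i+1$, because we can substitute their equations.

Let $v_c(i,p)\in\{0,\dots,K\}$ be the number of $k$ for which $R^{T^k}_{c,p}(i)$ holds. By monotonicity, $R^{T^k}_{c,p}(i)$ holds exactly when $v_c(i,p)\ge k$. We compute the bits of $v_c$ for $c=d,\dots,1$, most significant bit first. Each bit uses one block $(x_p)_{p\in Q}$.

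Consider the bit of weight $2^b$. Let $h(i,p)$ be the contribution of the higher bits of $v_c(i,p)$, which are already available. Put $\kappa(i,p)=h(i,p)+2^b$. The desired bit is $R^{T^k}_{c,p}(i)$ for $k=\kappa(i,p)$.

Define $x_p(i)$ by the right side of (1) for this $k$, replacing each atom $R^{T^k}_{c_r,r}(i+1)$ as follows.

- If $c_r>c$, use the known condition $v_{c_r}(i+1,r)\ge k$.
- If $c_r=c$ and $h(i+1,r)\ne h(i,p)$, use the known condition $h(i+1,r)>h(i,p)$.
- Otherwise $\kappa(i+1,r)=k$, and we use $x_r(i+1)$.

The first two replacements preserve truth values. So the desired bits solve the new equations, and the least solution lies below them.

For the converse, fix $k$ and iterate the block of (1) for $T^k$ and $c$, starting from false. The formulas are finite, so every true value appears after finitely many iterations. If $R^{T^k}_{c,p}(i)$ becomes true and $\kappa(i,p)=k$, then $x_p(i)$ holds in the least solution. This follows by induction on the iteration: each atom that was already true is replaced by a true condition, or by a variable that is true by the induction hypothesis. ∎

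Since $K\ge n$, we can list the sets $T_q$ in decreasing order and pad the list by repetition. A round then costs $nd\ell+2n$ variables, and the final test (2) costs $nd$. Lemma 5 gives Theorem 1. ∎

## 5. Proof of Theorem 2

The only inefficient step above is computing $(X,H)$ from $(Y,\Lambda)$. This step needs only polynomial space. Ranked certificates have short descriptions, so we can enumerate them and do the counting in Lemma 8 directly.

A weak automaton can run such a computation along its input, provided it can mark positions that are exponentially far apart. We show that it can either create such marks or decide acceptance directly.

### 5.1 Solving a summary through an oracle

We use the following result, due to OpenAI. See [9] for an exposition, and [10, §3.3.1] for the underlying search.

**Fact 10.** There is a deterministic algorithm with the following guarantee. It is given $\epsilon,\gamma\in(0,1)$ and oracle access to a map $f:[-1,1]^n\to[-1,1]^n$ satisfying $\|f(x)-f(y)\|_\infty\le(1-\gamma)\|x-y\|_\infty$. It returns $x$ with $\|f(x)-x\|_\infty\le\epsilon$. Its running time, including writing its queries, is polynomial in $n$, $\log(1/\epsilon)$ and $\log(1/\gamma)$.

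**Lemma 11.** The set $\operatorname{Win}(e)$ can be computed in deterministic time polynomial in $n$ and $d$, given an oracle for the questions "$S\models e(q)$?".

*Proof.* We apply the standard reduction to discounted games [14]. Assume $d\ge2$. Replace $e(q)$ by $(2,q)$ if it is $\top$, and by $(1,q)$ if it is $\bot$. These cases are detected by querying $\emptyset$ and $O$. The winning region is unchanged, and neither player can now get stuck.

Put $b=2n$, $\gamma=b^{-d-2}$, $\lambda=1-\gamma$ and $\operatorname{wt}(c)=(-1)^cb^{c-d}$. Define
$$f(x)_q=\max_{S\models e(q)}\ \min_{(c,p)\in S}\big(\gamma\operatorname{wt}(c)+\lambda x_p\big).$$
This is a $\lambda$-contraction of $[-1,1]^n$. To evaluate one coordinate, sort the $nd$ numbers in parentheses and query their upper level sets. Let $x^*$ be the fixed point.

Let $q\in\operatorname{Win}(e)$. Let Eve follow a positional winning strategy, and let Adam positionally choose outcomes that minimise $\gamma\operatorname{wt}(c)+\lambda x_p^*$. If $c_0,c_1,\dots$ are the emitted priorities, then $x_q^*\ge\gamma\sum_k\lambda^k\operatorname{wt}(c_k)$.

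The play consists of a stem of length less than $n$, followed by a cycle of length $m\le n$ whose largest priority $c$ is even. Since $\lambda^n\ge1/2$, the discounted weight of one traversal of the cycle is at least
$$b^{c-d}\Big(\frac12-\frac{n-1}{b}\Big)\ge b^{-d}.$$
Using $1-\lambda^m\le n\gamma$, we obtain
$$x_q^*\ge-n\gamma+\frac{b^{-d}}{2n}=n\gamma\ge\gamma.$$

Symmetrically, $x_q^*\le-\gamma$ for $q\notin\operatorname{Win}(e)$. Fact 10 with $\epsilon=\gamma^2/2$ gives a point within $\gamma/2$ of $x^*$. Its signs determine $\operatorname{Win}(e)$. ∎

### 5.2 Deciding acceptance or spreading out the marks

A Boolean circuit whose inputs are constants can be added to a system with one variable per gate. Each gate reads its inputs at the next position, where they have the same values. So any polynomial-time computation on constants has a polynomial-size system.

Let $L$ be a polynomial in $n$ and $d$ such that the polynomial-space computation of $(X,H)$ always halts in fewer than $2^L$ steps.

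We maintain an infinite predicate $M$ of *marks*, initially $\mathbb N$. Let $i^+$ denote the first mark after $i$. We perform $L$ stages, each of which simulates the algorithm of Lemma 11 from the beginning. We pad that algorithm to make a fixed number of queries.

For a query $(q,S)$, let $\beta(i)$ mean that $S\models e_{w[i,i^+)}(q)$. This is the predicate $E_{1,q}$, where
$$E_{c,p}(i)=\delta(p,w_i)\Big[r\mapsto\big(M(i+1)\wedge(c_r,r)\in S\big)\vee\big(\neg M(i+1)\wedge E_{c_r,r}(i+1)\big)\Big].$$
Answer the query "yes" if $M\wedge\beta$ is infinite. These answers are constants. They come from a genuine summary, namely the join of the summaries that occur infinitely often between consecutive marks.

A query *splits* if both $M\wedge\beta$ and $M\wedge\neg\beta$ are infinite. If no query of the stage splits, call the stage *stable* and leave $M$ unchanged. Otherwise, take the first splitting query and replace $M$ by
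$$\{i\in M:\beta(i)\wedge\neg\beta(i^+)\}.$$
The condition $\neg\beta(i^+)$ is expressed by the variable
$$y(i)=\big(M(i+1)\wedge\neg\beta(i+1)\big)\vee\big(\neg M(i+1)\wedge y(i+1)\big).$$
The new set is infinite and contains no two consecutive old marks. So the minimum distance between marks at least doubles.

If a stage is stable, all later stages repeat it. There are therefore two cases.

**Case 1: the last stage is stable.** Let $Y$ be the output of the simulated algorithm. Let $P$ consist of the marks from which onward every queried predicate $\beta$ agrees, at every mark, with the answer given. This is an infinite final segment of $M$, and it is definable using $\mathrm{Later}$.

Let $e^-$ and $e^+$ be the meet and the join of all summaries consistent with the answers. Both are themselves consistent with the answers. The algorithm runs identically on them, so
$$\operatorname{Win}(e^-)=\operatorname{Win}(e^+)=Y.$$
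Every factor $u$ between consecutive positions of $P$ satisfies $e^-\le e_u\le e^+$. Lemma 4 gives $W_i=Y$ for all $i\in P$. By Lemma 6, one more use of (1) decides acceptance.

**Case 2: no stage is stable.** Consecutive marks are now at distance at least $2^L$. We use these gaps to run the polynomial-space machine on an input given by constants.

Encode its configurations by polynomially many bits, with halting configurations fixed by the step function. Impose the equations
$$\operatorname{conf}(i)=\begin{cases}\text{the initial configuration}&\text{if }M(i+1),\\ \operatorname{step}(\operatorname{conf}(i+1))&\text{otherwise.}\end{cases}$$
In the usual encoding, each bit of the next configuration depends on a bounded number of bits. To make the equations positive, use one variable for each bit and another for its negation, all in one block.

By induction on the distance to the next mark, this block has a unique solution, which is the intended one. At every mark the machine has halted. So each output bit $o$ is available as the constant $\mathrm{Later}_{M\wedge o}$.

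Now run the procedure of Section 4.1, using a fresh copy of this construction to obtain $(X,H)$ in each round. Update $Y$ and $\Lambda$ by circuits on constants. Use (1) directly, without Lemma 9. Acceptance is decided by (2).

**The complete system.** We include the equations for both cases. A final variable selects between the right sides of their two acceptance equations, according to whether the last stage was stable. The values computed for the other case are irrelevant.

There are polynomially many variables. Each update of $M$ or $P$ adds a conjunct of polynomial length, so these predicates keep polynomial length. All equations can therefore be written down in polynomial time. Lemma 5 gives Theorem 2. ∎

## 6. Proof of Theorem 3

### 6.1 A property of weak automata

Let $U$ be a nonempty set of nonempty words. A state is *settled on $U$* if it accepts either all words of $U^\omega$ or none of them.

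**Lemma 12.** If a weak automaton has a state that is not settled on $U$, then for some $u\in U$, strictly more states are settled on $uU$ than on $U$.

*Proof.* Since $(uU)^\omega\subseteq U^\omega$, settled states remain settled.

Choose a strongly connected component $C$ that contains an unsettled state and from which no other such component is reachable. Dualisation preserves settledness, so we may assume that $C$ has odd priority. Let $T$ be the set of states that accept all of $U^\omega$.

We claim that for some unsettled $p\in C$ and some $u\in U$, Eve can force, from $p$ across $u$, that the last state lies in $T$.

Suppose not. Then, from every unsettled state of $C$ and across every $u\in U$, Adam can ensure that Eve gets stuck or that the last state lies outside $T$. If that state is settled, it rejects the remaining word of $U^\omega$. If it is unsettled, it belongs to $C$, and Adam repeats. A play in which he repeats forever stays in $C$, so he wins it. Thus every unsettled state of $C$ rejects all of $U^\omega$, a contradiction.

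For the $p$ and $u$ given by the claim, $p$ accepts all of $uU^\omega$, which contains $(uU)^\omega$. So $p$ is settled on $uU$. ∎

### 6.2 The Büchi automaton

Let $k=3t$ and $V=\mathbb Z/k\mathbb Z$. The states are $V\cup\{\alpha\}$, and the initial state is $0$. The state $\alpha$ has priority 2, and all others have priority 1. The transitions are as follows.

| state | $\mathtt r$ | $\mathtt o$ | $\mathtt s$ |
|---|---|---|---|
| $0$ | $k-1$ | $0\vee\alpha$ | $0$ |
| $j\ne0$ | $j-1$ | $j$ | $j$ |
| $\alpha$ | $\alpha$ | $\top$ | $\alpha\wedge0$ |

A *rule* is a pair $a=(q,S)$, with *head* $q\in V$ and *body* $S\subseteq V$. Encode it as
$$\langle a\rangle=\mathtt r^q\,\mathtt o\,\mathtt r^{k-q}\ \mathtt s^{\chi_0}\mathtt r\ \mathtt s^{\chi_1}\mathtt r\cdots\mathtt s^{\chi_{k-1}}\mathtt r,$$
where $\chi_j=1$ if $j\in S$, and $\chi_j=0$ otherwise. Across this word, the game proceeds as follows.

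- From $\alpha$, Eve wins.
- From $p\in V\setminus\{q\}$, play returns to $p$ without visiting $\alpha$.
- From $q$, Eve may *wait*, returning to $q$ without visiting $\alpha$. Alternatively she may *apply* the rule. Then $\alpha$ is visited, and Adam chooses the last state in $S\cup\{\alpha\}$.

For a set $K$ of rules, call a nonempty set $Y\subseteq V$ *$K$-closed* if every $q\in Y$ has a rule $(q,S)\in K$ with $S\subseteq Y$.

**Lemma 13.** Let $u$ be a nonempty concatenation of encoded rules, and let $K$ be the set of rules used. Then $u^\omega$ is accepted from some state of $V$ if and only if there is a $K$-closed set.

*Proof.* Given a closed set $Y$, Eve starts in $Y$. She repeatedly waits for a rule that has her current state as head and its body inside $Y$, and applies it. This strategy wins.

Conversely, let $Y\ne\emptyset$ be the set of states of $V$ from which $u^\omega$ is accepted. Since Eve can wait, a state of $V$ that is winning at some rule boundary is winning at all earlier boundaries. By periodicity, the winning states of $V$ are therefore exactly $Y$ at every boundary. From $q\in Y$, waiting forever loses. So a winning strategy eventually applies some rule $(q,S)$, and then $S\subseteq Y$. ∎

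### 6.3 The lower bound

Let $\mathcal B$ be an equivalent weak automaton with $m$ states. For $Z\subseteq V$, put
$$E(Z)=\{(q,S):q\in Z,\ S\subseteq Z,\ |S|\ge2t\}.$$

We maintain a set $Z\subseteq V$, a set $K\subseteq E(V)$, and a word $z$ that is a concatenation of encoded rules using exactly the rules of $K$. Initially $Z=V$, $K=\emptyset$ and $z=\varepsilon$. A rule of $K$ is *live* if its body is contained in $Z$. The invariants are:

- (J1) Fewer than $t$ rules are live.
- (J2) Every $(K\cup E(Z))$-closed set is contained in $Z$.

While $|Z|\ge2t$, we perform the following three steps, with
$$U=\{z\langle a\rangle:a\in E(Z)\}.$$

**Step 1: find an unsettled state.** Take any $a\in E(Z)$. A $(K\cup\{a\})$-closed set would lie in $Z$ by (J2), and would have at least $2t$ elements. Each element would be the head of $a$ or of a live rule. By (J1) there are at most $t$ such heads, so no such set exists. On the other hand, $Z$ is $(K\cup E(Z))$-closed.

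By Lemma 13, some state $j\in V$ therefore rejects the first of the following two words of $U^\omega$ and accepts the second:
$$w'=(z\langle a\rangle)^\omega,\qquad w''=\Big(\prod_{a'\in E(Z)}z\langle a'\rangle\Big)^\omega.$$
The prefix $\mathtt r^{k-j}$ takes $0$ to $j$. So $\mathcal B$ rejects $\mathtt r^{k-j}w'$ and accepts $\mathtt r^{k-j}w''$. Hence some state of $\mathcal B$ distinguishes $w'$ from $w''$, and that state is unsettled on $U$.

**Step 2: settle another state.** Lemma 12 gives a word $u=z\langle a\rangle\in U$. Replace $z$ by $z\langle a\rangle z$ and add $a$ to $K$. This replaces $U$ by $uU$, so the number of settled states increases. Invariant (J2) is unaffected.

**Step 3: restore (J1).** If fewer than $t$ rules are live, do nothing. Otherwise exactly $t$ are live. Choose a $t$-element set $T\subseteq Z$ that contains every element of $Z$ that is the head of a live rule.

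Each live body has at least $t$ elements in $Z\setminus T$, and $|Z\setminus T|\le2t$. By averaging, some $p\in Z\setminus T$ lies in the bodies of at least $t/2$ live rules. Delete $p$ from $Z$. These rules cease to be live, permanently, and (J1) holds again.

To check (J2), note that a closed set for the new data lies in the old $Z$, by the old (J2). It cannot contain $p$, because $p$ is the head neither of a previously live rule nor of a rule in the new $E(Z)$. Deleting $p$ only shrinks $U$, so settled states remain settled.

**Counting.** Every iteration settles a new state, so the loop stops after at most $m$ iterations. Each iteration adds at most one rule to $K$. When the loop stops, $t+1$ elements have been deleted from $Z$, and each deletion made at least $t/2$ further rules non-live. Therefore
$$m\ge|K|\ge t(t+1)/2.\qquad∎$$

## 7. What remains open

The Büchi and co-Büchi blow-ups are now determined up to a constant factor. For parity automata, the optimal number of states lies between $\Omega(n^2)$ and $O(n^3d\log^2n)$, and the exact exponent remains open. The polynomial-time construction of Theorem 2 uses many more states than that of Theorem 1, and we have not tried to optimise it.
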